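# The Ramanujan conjecture for cusp forms on GL(n) that are tempered at one place

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $F$ be a totally real field and $\pi$ a unitary cuspidal automorphic representation of $GL(n,\mathbb A_F)$. The local Langlands correspondence, obtained for $n<p$ in [H] and in general in [HT, He], attaches to $\pi_v$ a parameter $\bigoplus\rho_i\otimes S_{a_i}$. Here $\rho_i$ is an irreducible representation of the Weil group and $S_a$ is the $a$-dimensional representation of $SL(2)$. The *exponents* of $\pi_v$ are the real numbers $e_i$ for which $\rho_i|\cdot|^{-e_i}$ is bounded, counted with multiplicity $a_i\dim\rho_i$. The Ramanujan conjecture predicts that they vanish. Call a finite place *monodromy-free* if every $a_i$ is $1$. Unramified and supercuspidal places are monodromy-free.

**Theorem A.** *Let $n$ be arbitrary.*

*(i) The multiset of exponents of $\pi_v$ is the same at all monodromy-free finite places. Let $\theta(\pi)$ be its largest element.*

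*(ii) Suppose that $\pi$ is tempered at one such place, for instance that it has a supercuspidal component, or that at one real place it is induced from unitary characters. Then $\theta(\pi)=0$. In particular, $\pi$ satisfies the Ramanujan conjecture at every unramified finite place.*

*(iii) If $\pi$ is tempered at one place of any kind, then $\theta(\pi)\in\{0,\frac14\}$.*

Thus a Maass form on $GL(n)$ that is tempered at infinity, as almost all are [LM], is tempered at every unramified prime. We also deduce Ramakrishnan's refined multiplicity one conjecture for the representations in (ii) (Corollary 4.2).

The Ramanujan conjecture is known for regular algebraic polarizable representations [Ca] and for certain cohomological forms on $GL(2)$ over CM fields [ACC]. Those proofs use Galois representations attached to $\pi$. For general $\pi$ one has estimates such as $|e_i|\le\frac12-\frac1{n^2+1}$ [LRS]. Theorem A makes no algebraicity assumption.

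Langlands observed that functoriality controls exponents [La], and we follow him in using the tensor powers of $\pi$. To construct them we start from the idea of [H]: Galois representations make non-Galois transfer accessible for cohomological forms. In §1 we prove a converse theorem in which, unlike in [CPS], only cohomological twists occur. Trace formulas were used to prove converse theorems for $GL(2)$ by Venkatesh and in [BFL]. In §2 we construct non-solvable base change for the twists. This combines chains of congruences [Di, DP], auxiliary primes in the manner of [KW], and an analogue of Mazur's connectedness theorem for Hecke algebras [Ma]. In §3 we deduce non-Galois automorphic induction and then tensor products. Theorem A is proved in §4.

We do not obtain the full conjecture. The argument does not show that the constituents of a tensor product are unitary, so it does not exclude a cusp form with the same non-zero exponents at all unramified places. It also does not prove temperedness at archimedean places or at places with monodromy.

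## Notation

CM fields are imaginary, $E^+$ is the maximal real subfield of $E$, and a bar or $c$ denotes complex conjugation. We call $E$ **admissible** if $E/E^+$ is unramified at all finite places and $E$ contains no root of unity of odd order $>1$.

**Cohomological** means regular algebraic, conjugate self-dual and cuspidal. Such a $\tau$ is tempered. For each $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$ it has a Galois representation $r_\iota(\tau)$, compatible with the local correspondence at all finite places [BLGGT, Theorem 2.1.1], [Ca].

We identify local representations with their parameters, and form tensor products, restrictions and inductions place by place. We use freely the results of [JS]. An isobaric representation is determined by almost all its components, and the exponents of a unitary cuspidal representation lie in $(-\frac12,\frac12)$.

## 1. A converse theorem with cohomological twists

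In this section $E$ is admissible, $F=E^+$, $\mathbb A=\mathbb A_E$, $m\ge2$ and $N=2m+1$. Let $S$ be a finite set of places of $F$. It contains the infinite places and three finite places $a,b,w$ that split in $E$, with $a\nmid2$. Let $\psi=\psi_F\circ\mathrm{Tr}$ be an additive character unramified outside $S$. Fix a depth zero supercuspidal representation $\rho$ of $GL(N,F_b)$, and characters $\chi_j$ of $\mathcal O_w^\times$ of conductor exponent $2j$.

For a weight $\mu$, let $\mathcal F_j(\mu)$ be the set of cohomological $\tau$ on $GL(N,\mathbb A)$ of weight $\mu$, unramified outside $a,b,w$, such that at fixed places of $E$ above these three:

- $\tau_a$ has depth zero;
- $\tau_b$ is an unramified twist of $\rho$;
- $\tau_w$ is a sum of $N-1$ unramified characters and one character extending $\chi_j$.

Put $Q_j=q_w^{4mj}$.

**Theorem 1.1.** *Let $\Pi=(\Pi_v)_{v\notin S}$ be unramified parameters of dimension $m$ over $E$ with bounded exponents, whose determinants come from a Hecke character $\omega$. Suppose that there are a constant $B$ and weights $\mu$ arbitrarily far from the walls with the following property. For large $j$ and all $\tau\in\mathcal F_j(\mu)$, the function $L^S(s,\Pi\times\tau)$ is entire, has polynomial growth in vertical strips, and satisfies*
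$$L^S(s,\Pi\times\tau)=\epsilon_j\,Q_j^{1/2-s}\,\gamma_\mu(s)\,L^S(1-s,\check\Pi\times\check\tau).$$
*Here $\epsilon_j\ll Q_j^B$ does not depend on $\tau$. The function $\gamma_\mu$ depends on neither $\tau$ nor $j$, and is holomorphic with polynomial growth in vertical strips in $\mathrm{Re}\,s\le-B$.*

*Then some isobaric representation has component $\Pi_v$ at every $v\notin S$.*

We may twist so that $\omega$ is unitary. In the proof, $B$ denotes constants that may change from line to line but depend neither on $\mu$ nor on the number $\varepsilon$ below. Implied constants may depend on both. We will choose $\varepsilon$ small in terms of the $B$'s, and then choose $\mu$.

We write $\|g\|$ for the adelic height of a matrix. For a subspace $\mathcal S\subset E^m$ of row vectors, $h_g(\mathcal S)$ is the product of the local norms of a Plücker vector of $\mathcal Sg$.

**The kernel.** Let $G$ be the unitary group of the form ${}^t\bar x'x+{}^t\bar xx'+x_0\bar x_0$ on triples $(x,x_0,x')\in E^m\oplus E\oplus E^m$. Let $\Lambda$ be the first summand and $P$ its stabilizer. The Levi subgroup of $P$ consists of the elements $\mathrm{diag}(g,\zeta,{}^t\bar g^{-1})$, written $m(g)$ when $\zeta=1$. For a column vector $\theta$ put
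$$n(\theta)(x,x_0,x')=\big(x+\theta x_0-\tfrac12\theta\,{}^t\bar\theta x',\ x_0-{}^t\bar\theta x',\ x'\big).$$
Let $N_m\subset GL(m)$ and $N_G\subset P$ be the standard maximal unipotent subgroups. Let $\psi_G$ be the generic character of $N_G$ that is standard on $N_m$ and takes the value $\psi(\theta_m)$ at $n(\theta)$.

Let $q$ be the idele $\varpi_w^j$, so that $|q|^{-m}=Q_j^{1/2}$. Define $f=\bigotimes f_v$ on $G(\mathbb A_F)$ as follows.

- At a finite $v\ne a,b,w$, take the characteristic function of $G(\mathcal O_v)$. At $a$, take that of the pro-$p$ Iwahori subgroup.
- At $b$, inflate to $G(\mathcal O_b)$ the Bessel function of the finite cuspidal representation contained in $\rho$.
- At $w$, let $K_j\subset GL(N,\mathcal O_w)$ consist of the matrices whose off-diagonal entries in the middle row and column are divisible by $q$. Take $c_j\chi_j(k_{00})$ on $K_j$, where $k_{00}$ is the middle entry and $c_j$ is a constant.
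- At infinity, take a $K$-finite matrix coefficient of the generic discrete series of weight $\mu$. Then $f_\infty(x)\ll\|x\|^{-A}$, where $A\to\infty$ as $\mu$ leaves the walls [TV].

For a diagonal $t\in GL(m,E_S)$ and $v\in S$ put
$$J_v(x)=\int_{N_G(F_v)}f_v(x^{-1}u\,m(t_v))\,\psi_G(u)^{-1}du .$$
Take $t_\infty=1$ and $t_w=q^{-1}$. Choose the other $t_v$ and the archimedean vectors so that every $J_v(m(t_v))$ is non-zero; at infinity this is possible by genericity [SV, §6.3]. Choose $c_j\le1$ so that $J_w(m(t_w))=1$. The function $h\mapsto J_w(m(hq^{-1}))$ is then supported on $N_m\,GL(m,\mathcal O_{E_w})$ and is independent of $j$.

Let $K(y,x)=\sum_{\gamma\in G(F)}f(y^{-1}\gamma x)$. The number of $\gamma$ with $y^{-1}\gamma x$ in a fixed compact set is $O(\|y\|^B)$, uniformly in $x$. Hence
$$\sum_{\|(y^{-1}\gamma x)_\infty\|\ge Y}|f(y^{-1}\gamma x)|\ll\|y\|^BY^{B-A}.\tag{1.1}$$

The function $K(y,\cdot)$ is a finite sum of cusp forms. By [Lab, Corollaire 5.3], its constituents have base changes to $GL(N,\mathbb A)$, compatible at the infinite, split and unramified places. They are cuspidal because of $b$, and they lie in $\mathcal F_j(\mu)$. Indeed, $K_j$ is conjugate to $K_0(\varpi_w^{2j})$, so $\tau_w$ has conductor exponent at most $2j$ [JPS], while its determinant has conductor exponent $2j$. This forces the required shape.

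Let $W^S$ be the normalized spherical $\psi^{-1}$-Whittaker function of $\Pi$. Let $\lambda$ run over the dominant integral diagonal matrices outside $S$, modulo units. Put $\mathbf N\lambda=|\det\lambda|^{-1}$, $\kappa=(m+1)/2$ and
$$a(\lambda)=\delta_m(\lambda)^{-1}W^S(\lambda)\,\mathbf N\lambda^{\kappa}\ll\mathbf N\lambda^B,$$
where $\delta_m$ is the modulus character of the Borel subgroup of $GL(m)$. Let $\ell_\lambda(\varphi)$ be the $\psi_G$-Whittaker coefficient of $\varphi$ at $m(t\lambda)$.

**Lemma 1.2.** *Let $\beta\in C_c^\infty(\mathbb R_{>0})$ and $X=RQ_j^{1/2}$ with $R\ge1$. There are numbers $a'(\lambda)$ such that, for every $\varphi=K(y,\cdot)$,*
$$\sum_\lambda a(\lambda)\beta(\mathbf N\lambda/X)\,\ell_\lambda(\varphi)=\sum_\lambda a'(\lambda)\,\ell_\lambda(\varphi),\tag{1.2}$$
*and $a'(\lambda)\ll_\sigma X^B(1+R^{1/2}\mathbf N\lambda/X)^{-\sigma}$ for every $\sigma>0$.*

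*Proof.* Take $\varphi$ in one constituent, with base change $\tau$. The unramified computation for $U(2m+1)\times GL(m)$ [BAS] gives
$$\sum a(\lambda)\ell_\lambda(\varphi)\mathbf N\lambda^{-s}=\ell_1(\varphi)\,L^S(s,\Pi\times\tau)/D(s).$$
Here $D(s)$ is an Asai Euler product of $\Pi$ at $2s$, independent of $\tau$. Since $\check\tau\cong\tau^c$, the same formula for $\check\Pi^c$ expresses the dual $L$-function through the same $\ell_\lambda$.

Expand $1/D(s)=\sum d(k)k^{-s}$. The terms with $k>R^{1/2}$ involve only $\mathbf N\lambda\ll X/R^{1/2}$. For $k\le R^{1/2}$, apply Mellin inversion and the functional equation to the sum of length $X/k$. In the dual sum the $l$-th term has weight $\ll_\sigma Q_j^B(lX/kQ_j)^{-\sigma}$ for all $\sigma\ge B$, and $kQ_j/X\le X/R^{1/2}$. None of the resulting coefficients depends on $\tau$. ∎

Define a function on $GL(m,E_S)$, independent of $j$, by
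$$W_1(h)=|\det h|^{-\kappa}\,\beta(|\det h|)\prod_{v\in S}J_v(m(hq^{-1})),$$
with $\beta$ chosen so that $W_1\ne0$. Let $\Phi^S$ be the characteristic function of the integral row vectors outside $S$, let $e=(0,\dots,0,1)$, and put
$$\Psi_1(\theta,g)=\sum_{\gamma\in N_m(E)\backslash GL(m,E)}\psi(-e\gamma\theta)\,W_1(\gamma g)\,W^S(\gamma g)\,\Phi^S(e\gamma g).$$

Take $y=n(\theta)m(gq^{-1})$ and $X=|\det g|^{-1}$. Then the terms with $\gamma\in P(F)$ on the left of (1.2) add up to $X^{-\kappa}\Psi_1(\theta,g)$. To see this, unfold the integral over $N_G$. The component $\zeta$ of a contributing $\gamma$ is a unit of absolute value one that is congruent to $1$ at $a$, so $\zeta=1$. Outside $S$ the integral is supported on $N_m\lambda\,GL(m,\widehat{\mathcal O}^S)$, and at $\lambda$ it equals $\delta_m(\lambda)\mathbf N\lambda^{-2\kappa}$. The product formula gives the claim. In particular, $\Psi_1$ converges absolutely and locally uniformly, and the sum of the absolute values is $O(\|g\|^B)$.

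We now make $W_1$ homogeneous. Choose $h_0$ with $W_1(h_0)\neq0$ and a small bump function $\phi_0$ at $eh_0$, so that
$$W_0(h)=\int_{E_S^\times}W_1(zh)\phi_0(zeh)\omega(z)^{-1}dz$$
does not vanish at $h_0$. Let $U(g)$ be the sum of $(W_0W^S)(\gamma g)$ over the rational mirabolic subgroup modulo $N_m(E)$. For $\xi\in E^m\setminus0$ put $u(\xi;g)=U(\gamma g)$, where $e\gamma=\xi$. Since $\omega$ is a Hecke character, this depends only on the line through $\xi$.

Fix a smooth function $\Phi_S$ of compact support in $\prod_{v\mid S}(E_v^m\setminus0)$, equal to $1$ near the product of the unit spheres. Put $\Phi=\Phi_S\Phi^S$ and
$$\Psi(\theta,g)=\sum_{\xi\ne0}\psi(-\xi\theta)\,u(\xi;g)\,\Phi(\xi g).$$
Fourier inversion applied to $\phi_0(z\xi)\Phi_S(\xi)$ gives
$$\Psi(\theta,g)=\iint k(z,x)\,\Psi_1(\theta+gx,gz)\,dz\,dx,\tag{1.3}$$
where $k$ has compact support in $z\in E_S^\times$ and is Schwartz in $x\in E_S^m$. The same expressions with absolute values show that $U$ is well defined, continuous, and $O(\|g\|^B)$.

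Let $\delta_H$ be the scalar idele equal to $1/H$ at the infinite places. Say that $\xi\in\mathcal O_E^m\setminus0$ is **$Z$-resonant** for $(\theta,H)$ if
$$|\xi|\le Z\quad\text{and}\quad\xi\theta\in E+\widehat{\mathcal O}_E+\{x\in E_\infty:|x|\le Z/H\}.$$

**Lemma 1.3.** *Let $\varepsilon>0$ be small, and let $\mu$ be far enough from the walls. Suppose $|\det g|\asymp1$ and $\|g\|\le H$. Then either $\Psi(\theta,\delta_Hg)\ll H^{-2}$, or there is a subspace $\mathcal S\ne0$, spanned by $(H^\varepsilon\|g\|)^B$-resonant vectors, with $h_g(\mathcal S)\le H^{B\varepsilon}$.*

*Proof.* In (1.3) the range $|x|>H^\varepsilon$ is negligible, so it suffices to treat $\Psi_1$. Put $X=|\det\delta_Hg|^{-1}$ and choose $j$ so that $R=X/Q_j^{1/2}\asymp H^\varepsilon$. Reduce $\theta$ modulo $E^m$ to a compact set, and take $y=n(\theta)m(\delta_Hgq^{-1})$.

Both sides of (1.2) are built from values $f(h)$, where $h=y^{-1}\gamma u\,m(t\lambda)$. Let $Y=R^{c_0}$, with $c_0$ small in terms of $B$. If $A$ is large, (1.1) and Lemma 1.2 allow us to discard the terms with $\|h_\infty\|\ge Y$, and also the terms on the right with $\mathbf N\lambda>XR^{-1/4}$. The error is $O(X^{-\kappa}H^{-2})$.

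Consider a remaining term with $f(h)\ne0$. Measure heights of subspaces of $E^N$ after applying $y^{-1}$. Then $\Lambda$ has height $R$. Since $h$ is integral at the finite places,
$$\mathrm{ht}(\gamma\Lambda)\ll Y^B|\det t\lambda|^{-1}\asymp Y^BR\,\mathbf N\lambda/X.\tag{1.4}$$
If $\gamma\in P(F)$, this gives $\mathbf N\lambda\gg XY^{-B}$, so no such term remains on the right. On the left these terms give $X^{-\kappa}\Psi_1$, up to the same error. The first alternative therefore holds unless some remaining term has $\gamma\Lambda\ne\Lambda$.

In that case let $\mathcal S=\{{}^t\bar x':(x,x_0,x')\in\gamma\Lambda\}$. An isotropic vector with $x'=0$ lies in $\Lambda$. Hence $\mathcal S\ne0$ and $\gamma\Lambda\cap\Lambda=\mathcal S^\perp$. The projection of $\gamma\Lambda$ to the last summand has height $h'=h_g(\mathcal S)R^{-\dim\mathcal S/m}$, up to a bounded factor. By duality, $\mathcal S^\perp$ has height $\asymp Rh'$. Thus $\mathrm{ht}(\gamma\Lambda)\gg Rh'^2$, and (1.4) gives $h_g(\mathcal S)\ll Y^BR$.

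Every line in $E^N$ has height at least $(R\|g\|)^{-B}$, as one sees from its last non-zero block. By Minkowski's theorem, $\gamma\Lambda$ has a basis whose images under $y^{-1}$ are integral and of archimedean size at most $Z=(R\|g\|)^B$. Write $\mathfrak B=\widehat{\mathcal O}_E\times\{|x|\le Z\}$. For such a basis vector, with $\xi={}^t\bar x'$, the last two blocks give
$$\xi\delta_Hgq^{-1}\in\mathfrak B^m,\qquad\bar x_0+\xi\theta\in q\,\mathfrak B.$$
The factor $q$ in the second relation comes from $h_w\in K_j$. Now $q=\alpha\delta_Hz$ with $\alpha\in E^\times$ and $\|z\|\ll R^B$. After clearing denominators, $\xi/\alpha$ is therefore zero or $Z^B$-resonant. ∎

**Lemma 1.4.** *Suppose $|\det g|=1$ and $\|g\|\le H^\varepsilon$. For a suitable $Z=H^{B\varepsilon}$, we have $\Psi(\theta,\delta_Hg)\ll H^{-1}$ unless $\theta\in E^m+\Theta$. Here $\Theta$ is defined by*
$$\theta_v\in g_v\mathcal O_v^m\ \ (v\nmid S),\qquad|\theta_v|\le Z\ \ (v\mid S\text{ finite}),\qquad|\theta_\infty|\le Z/H.$$

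*Proof.* We begin with a local identity at a fixed place $v$ of $E$ outside $S$. For any proper non-zero subspace $\mathcal T\subset E_v^m$ and any $k\ge1$,
$$U(g)=\sum_xc_xU(gx).\tag{1.5}$$
Here $x\in GL(m,E_v)$ has unit determinant and multiplies all norms on $\mathcal T$ by a common factor at least $q_v^k$. Moreover $\|x\|$ and $\sum|c_x|$ are at most $B^k$.

To prove this, we may assume that $\mathcal T$ is spanned by the last $s$ coordinates. Let $d=\mathrm{diag}(\varpi^sI_{m-s},\varpi^{s-m}I_s)$, and let $I$ be the Iwahori subgroup. The operator $V=[IdI]$ is invertible on the finite-dimensional space of $I$-fixed vectors in the module generated by $W_v$. Its $i$-th power is a sum of translations by elements $nd^i$, with $n$ integral and acting trivially on $\mathcal T$. Write $1=V^kV^{-k}$ and express $V^{-k}$ as a polynomial of bounded degree in $V$. This gives (1.5).

Choose $r=O(k)$ such that every $x\varpi^r$ is integral. The integrality of $\xi g_v$ can be detected by additive characters, so
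$$\Psi(\theta,\delta_Hg)=\omega(\varpi)^{-r}\sum_xc_x\ \operatorname*{avg}_{\theta'\in g_v\mathcal O_v^m}\Psi(\theta+\theta',\delta_Hgx\varpi^r).\tag{1.6}$$

Take $q_v^k\asymp H^{B\varepsilon}$, then $Z_1=H^{B\varepsilon}$ with a larger $B$. Let $\mathcal S^*$ be the span of the $Z_1$-resonant vectors for $(\theta,H)$. If $\mathcal S^*=0$, Lemma 1.3 applies directly.

If $0\ne\mathcal S^*\ne E^m$, use (1.6) with $\mathcal T=\mathcal S^*_vg_v$. Renormalize the determinant by a real scalar, which increases $H$ by at most a factor $H^{B\varepsilon}$, and apply Lemma 1.3 to each term. A subspace as in its second alternative lies in $\mathcal S^*$, by the choice of $Z_1$. Its height for $gx$ is therefore at least $q_v^k\|g\|^{-B}$, which is too large by the choice of $k$. So $\Psi\ll H^{B\varepsilon-2}$.

If $\mathcal S^*=E^m$, Cramer's rule shows that, modulo $E^m$,
$$\theta\text{ has finite part with denominator at most }Z_2,\quad\text{and}\quad|\theta_\infty|\le Z_2/H,\tag{1.7}$$
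where $Z_2=H^{B\varepsilon}$. Thus $\Psi\ll H^{-1}$ unless (1.7) holds.

Finally, suppose that (1.7) holds and that $\theta_v\notin g_v\mathcal O_v^m$ for some $v$ outside $S$. Then $q_v\le Z_2^B$. Use (1.6) at this $v$, with the single term $x=1$. Take $\mathfrak p_v^r=(\alpha)$ principal, of norm between $Z_2^C$ and $Z_2^{C+B}$ for a large constant $C$, and take $\alpha$ with all conjugates of comparable size.

Since $\Psi(\alpha\theta,\alpha g)=\Psi(\theta,g)$, each term has the form $\Psi((\theta+\theta')/\alpha,\delta_{H'}g')$ with $H'\asymp H|\alpha|$ and $\|g'\|\ll\|g\|$. The new argument has archimedean size $\ll Z_2/H'$ and denominator at most $H^{B\varepsilon}$. Its norm at $v$ is at least $q_v^r\|g\|^{-B}$. For small $\varepsilon$, such a representative is unique in its class modulo $E^m$, by the product formula. Hence the new argument violates (1.7) for $H'$, and each term is $O(H^{-1})$. ∎

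**Lemma 1.5.** *The function $u$ extends continuously to $\mathbb P^{m-1}(E_S)\times GL(m,\mathbb A)$, and the extension is bounded by a constant times a power of $\|g\|$.*

*Proof.* We may assume $|\det g|=1$. Let $M(T)$ be the maximum of $|u(\xi;g)|$ over the rational points of height at most $T$, so that $M(T)\ll(T\|g\|)^B$. Fix a small $c>0$, depending only on $E$, $S$ and $m$. For large $T$, every point of $\mathbb P^{m-1}(E_S)$ is within $\frac12T^{-c}$ of a rational point of height at most $T^{1/2}$.

Let $T\ge\|g\|^{B/\varepsilon}$ be large. Let $\xi_1,\xi_2$ have heights at most $T$ and $T^{1/2}$ respectively, and distance at most $T^{-c}$. We claim that
$$u(\xi_1;g)-u(\xi_2;g)\ll T^{B\varepsilon-c}M(T^{1+B\varepsilon})+T^{-c}.\tag{1.8}$$

Take $H^{[E:\mathbb Q]}\asymp T\|g\|^B$. After multiplying $g$ by a bounded scalar idele, we can scale $\xi_1$ so that $\xi_1\delta_Hg$ is integral outside $S$ and lies on the unit spheres at $S$. Next scale $\xi_2$ so that $\xi_2\delta_Hg$ is integral outside $S$ and is within $T^{-c}\|g\|^B$ of $\xi_1\delta_Hg$ at $S$. This is possible because the allowed scalars contain an adelic box of large volume, hence a point of $E$.

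Recover both values of $u$ from $\Psi$ by Fourier inversion on $E^m\backslash\mathbb A^m$. By Lemma 1.4 we may integrate over $\Theta$ only. There $\psi(\xi_1\theta)-\psi(\xi_2\theta)\ll T^{B\varepsilon-c}$. The volume of $\Theta$ times the number of terms of $\Psi$ is $O(T^{B\varepsilon})$, and these terms have height at most $T^{1+B\varepsilon}$. This proves (1.8).

Suppose $M(T)\ll\|g\|^CT^\sigma$ with $0\le\sigma\le B$. For small $\varepsilon$, (1.8) gives the same bound with $\sigma$ replaced by $\max(\sigma/2,\sigma-c/2)$ and a larger $C$. After finitely many steps $\sigma\le c/4$, and the right side of (1.8) is $O(\|g\|^CT^{-c/2})$.

Given $x\in\mathbb P^{m-1}(E_S)$, put $T_{i+1}=T_i^2$ and choose $\xi_i$ of height at most $T_i^{1/2}$ within $\frac12T_i^{-c}$ of $x$. Then $u(\xi_i;g)$ converges, uniformly in $x$ and locally uniformly in $g$. The limit does not depend on the choices. It is continuous, and it equals $u(x;g)$ when $x$ is rational. ∎

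*Proof of Theorem 1.1.* Put $\varphi(g)=u(eh_0g_S^{-1};g)$. Since $u(\xi;\gamma g)=u(\xi\gamma;g)$, this function is left $GL(m,E)$-invariant. It is continuous and of moderate growth, and outside $S$ it is a Hecke eigenfunction with parameters $\Pi_v$. It equals $U$ when $g_S\in N_m(E_S)h_0$. Its Whittaker coefficient at $h_0$ is therefore $W_0(h_0)\ne0$.

Smooth $\varphi$ at $S$, and take a minimal standard parabolic along which the constant term is non-zero. This constant term is cuspidal on the Levi subgroup $M=\prod_{i=1}^rGL(m_i)$. Pair a suitable translate of it over $M(E)\backslash M(\mathbb A)^1$ with a cusp form in some $\bigotimes\sigma_i$. We obtain a non-zero continuous function on the split centre $\mathbb R^r$.

Let $\alpha_{ik}$ be the Satake parameters of $\sigma_i$ at $v\notin S$. On the span of the translates of our function, the Hecke relations say that $\prod_{i,k}(X-\alpha_{ik}T_{i,v})$ is the characteristic polynomial of $\Pi_v$. Here $T_{i,v}$ is translation by $\log q_v$ in the $i$-th coordinate. So each $T_{i,v}$ satisfies a polynomial equation.

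Take a joint eigenfunction of these operators for two places of different residue characteristics. It is an eigenfunction for a dense group of translations, hence an exponential. Thus there are $s_i$ with $\Pi_v=\bigoplus\sigma_{i,v}|\cdot|^{s_i}$ for all $v\notin S$. ∎

## 2. Non-solvable base change for cohomological representations

**Theorem 2.1.** *Let $E\subset L$ be admissible CM fields and $N\ge5$ a prime. Let $\tau$ be cohomological on $GL(N,\mathbb A_E)$, with $r_\iota(\tau)|_{G_L}$ irreducible for almost all $\ell$ and all $\iota$. Then $r_\iota(\tau)|_{G_L}$ comes from a cohomological representation $\tau_L$.*

We use the following known results. "Connects" and "potentially diagonalizable" have the meanings of [BLGGT, §1]. "Steinberg" includes unramified twists.

**(A)** Automorphy ascends and descends along solvable CM extensions over which the representation stays irreducible [BLGGT, Lemma 2.2.2]. Solvable extensions exist with finitely many prescribed completions and disjoint from a given field [CHT, Lemma 4.1.2].

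**(B)** In an irreducible regular compatible system over $M$, the reductions are irreducible over $M(\zeta_\ell)$ for a set of $\ell$ of density one [BLGGT, Proposition 5.3.2].

**(C)** Let $M$ be CM, with $\zeta_\ell\notin M$ if $\ell$ is odd. Let $r$ be a finitely ramified, regular de Rham representation of $G_M$ of odd dimension $N$, with $r^c\cong\check r\epsilon^{1-N}$. Suppose that $\bar r\cong\bar r_\iota(\tau')$ for a cohomological $\tau'$, and that $\Gamma=\bar r(G_{M(\zeta_\ell)})$ is irreducible. Then $r$ is automorphic in each of the following cases.

1. $\ell\ge2N+2$, and both representations are potentially diagonalizable above $\ell$. This includes the Fontaine–Laffaille case [BLGGT, Theorem 4.2.1, Lemma 1.4.3].
2. $\ell\ge2N+2$, both are potentially crystalline above $\ell$, and at each finite place they connect over a finite extension ([BLGGT, Theorem 2.3.1] and (A)).
3. Both are ordinary, $\Gamma$ contains a regular semisimple element, its semisimple elements span $\mathfrak{gl}_N$, and $H^1(\Gamma,-)$ vanishes on $\overline{\mathbb F}_\ell$, $\mathfrak{gl}_N$ and $\mathfrak{gl}_N/\overline{\mathbb F}_\ell$. See [T1, Theorem 9.1] and [T3, §7] for odd $\ell$, and [BCGP, §5] for $\ell=2$.

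**(D)** Suppose $\ell\ge2N+2$, $\zeta_\ell\notin M$, and that $r_\iota(\tau')$ is potentially diagonalizable with reduction $\bar r$ irreducible over $M(\zeta_\ell)$. Fix finitely many places split over $M^+$, including those above $\ell$ and those where $\bar r$ ramifies. Choose local lifts there, regular and potentially diagonalizable above $\ell$. Then $\bar r$ has a cohomological lift that connects to the chosen lifts and is unramified elsewhere [BLGGT, Theorem 4.4.1]. Steinberg and supercuspidal inertial types are preserved [BLGGT, Lemmas 1.3.2, 1.3.4].

**(E)** There is a non-zero $\mathcal P\in\mathbb Z[X_1,\dots,X_N]$ with the following property [LLHLM, Theorem 7.3.2, for unramified coefficients]. Consider the tame type of $G_{\mathbb Q_\ell}$ formed by the conjugates of $\omega_N^e$, where $\omega_N$ is a fundamental character and $e$ has digits $d_i$ in base $\ell$. Call it *generic* if $\mathcal P(d)\not\equiv0\pmod\ell$. For a generic type and a semisimple $\bar r$ over a sufficiently large finite field $k$, the $W(k)$-algebra of potentially crystalline lifts of this type with weights $0,\dots,N-1$ is a domain or zero.

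We may take $\mathcal P$ symmetric. We may also take it invariant under translation by $(1,\dots,1)$, for large $\ell$. Indeed, twisting the type translates its lowest alcove presentation, so $\mathcal P$ can be replaced by the leading coefficient in $c$ of $\mathcal P(X+c)$.

Let $J\ge N$ be the constant of [LP, Theorem 0.2] for $GL(N)$. A **standard datum** consists of the following.

(a) A solvable CM extension $E'/E$ with $L'=LE'$ admissible, and a finite set $T$ of primes. The set $T$ contains the primes $\le N^2$ and those ramified in $L'$. Every place of $E'$ above $T$ is split over $E'^+$.

(b) A finite set $\mathcal V$ of split places of $E'^+$, prime to $T$, that generates the class group of the norm one torus. Call an algebraic number *small* if it has degree at most $N$ over $E'$, has all archimedean absolute values $1$, is a unit outside $\mathcal V$, and has valuations in $[-1,1]$ at $\mathcal V$. There are finitely many small numbers. We require that some prime of $T$ split completely in the field they generate over $E'$.

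(c) Two places $a_1,a_2$ of $E'$ of degree one, outside $\mathcal V$, above primes $\ell_1,\ell_2\notin T$. They split completely in $L'$ and in every extension of $L'$ of degree $\le J$ unramified outside $T$. At $a_i$ we fix a generic tame supercuspidal type whose characters have prime order $p_i$. The primes $\ell_1,\ell_2,p_1,p_2$ are distinct and large in terms of $N$ and $T$.

Let $\mathcal G$ be the set of cohomological representations over $E'$ of weight $0$ that are Steinberg above $T$, have the given types at the $a_i$, and are unramified away from $T$, $a_i$ and $\bar a_i$. A representation over an extension $E''$ of $E$ is called **good** if its Galois representation is automorphic over $LE''$. Goodness is preserved by $\mathrm{Aut}(\mathbb C)$.

**Lemma 2.2.** *There is a standard datum for which $\mathcal G$ contains a good member, and also a member that is good if and only if $\tau$ is.*

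*Proof.* Let $\tau_0$ be cohomological and induced from a Hecke character of a cyclic CM extension of degree $N$ disjoint from $L$. It is good by [AC]. Its Galois representations stay irreducible over $L$, because the weights are distinct.

We modify $\tau$ and $\tau_0$ simultaneously, using (D). By (A) and (C1), no step changes goodness. In each step the residual characteristic is chosen by (B), so that both reductions are irreducible over the relevant cyclotomic extension of the compositum with $L$.

*Step 1.* Take a large prime $p$, unramified in $L$, at which both representations are Fontaine–Laffaille. Let $T_0$ consist of $p$, the primes $\le N^2$, and the primes where $L$, $\tau$ or $\tau_0$ ramifies.

Choose a solvable totally real $R/E^+$, disjoint from the fields in play, that makes both reductions and the mod $p$ cyclotomic character locally trivial above $T_0$. Require also that $R$ split at finitely many other places, at which the completions of $L$ have no common non-trivial root of unity of odd order.

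Next choose large primes $t_1,t_2,t_3\equiv7\pmod8$ and put $k_i=\mathbb Q(\sqrt{-t_i})$. By Dirichlet's theorem we can arrange that the primes of $T_0$ and those ramified in $ER$ split in $k_1$, and that $t_i$ splits in $k_{i+1}$, with indices modulo $3$. Put $E_1=ERk_1k_2k_3$. Let $T_1$ consist of $T_0$ and the primes ramified in $E_1$. All places above $T_1$ are split over $E_1^+$, and $LE_1$ is admissible.

Lift both reductions over $E_1$ to weight $0$. Prescribe $1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-N}$ above $p$, and Steinberg lifts above the rest of $T_0$. From now on, the Steinberg components make the Galois representations irreducible over every finite extension.

*Step 2.* Take a large prime $p'$ split in $k_1$. Choose a prime $t$ that splits completely in $LE_1(\zeta_{p'})$ and in the fields cut out by the two reductions mod $p'$. By Kummer theory and Chebotarev's theorem, we can also make the order modulo $t$ of each prime of $T_1$ divisible by any prescribed integer.

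Put $E'=E_1\mathbb Q(\zeta_t)^+$. At each place above $T_1\cup\{t\}$ where our representations are unramified, their reductions are now trivial and the norm is $1$ mod $p'$. Choose $\mathcal V$. Then choose a prime $t'$ that splits completely in all the fields just used and in the field of (b). Put $T=T_1\cup\{t,t'\}$. Lift again, keeping the components above $p'$, so as to be Steinberg at every place above $T$.

*Step 3.* Let $M_0/E'$ be a finite Galois extension containing the fields listed in (c), and fix $v$ above $T$. Choose a large prime $p_1$, split in $k_1$, modulo which the order of $q_v$ is divisible by a high power of $N$. Such primes have positive density.

A suitable power of a Frobenius element at $v$ is then trivial on $M_0$ and acts on $\mu_{p_1}$ through an element $\zeta\in\mathbb F_{p_1}^\times$ of order $N$. Since $v$ is a Steinberg place, its eigenvalues in each reduction form a coset of the $N$-th roots of unity. Choose a degree one place $a_1$ with this Frobenius class and with $\ell_1$ large. At $a_1$ both reductions lift to irreducible tame representations with inertial character $\omega_N^e$, where $e=(\ell_1^N-1)j/p_1$ and $j$ is any integer with $0<j<p_1$.

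We choose $j$ to make this type generic. The digits of $e$ are congruent modulo $\ell_1$ to the numbers $-\{j\zeta^i/p_1\}$. As $p_1\to\infty$, the points $(j\zeta^i/p_1)_i$ equidistribute in the torus $\sum x_i=0$ of $(\mathbb R/\mathbb Z)^N$, because the $N$-th cyclotomic polynomial is irreducible. A translation invariant $\mathcal P$ vanishes on no hyperplane $\sum x_i=\mathrm{const}$. So some $j$ gives a non-zero rational value of $\mathcal P$, and the type is generic for large $\ell_1$.

Lift with this type at $a_1$, keeping all other types. Then repeat Step 3 to obtain $p_2$ and $a_2$. ∎

**Lemma 2.3.** *Let $\tau_1\in\mathcal G$ and $\ell\in T$. Then the image of $G_{L'(\zeta_\ell)}$ under $\bar r_\iota(\tau_1)$ satisfies the conditions of (C3).*

*Proof.* Let $H$ be the image of $G_{L'}$. The decomposition group at $a_1$ maps onto an irreducible subgroup $\langle s,\phi\rangle$. Here $s$ has order $p_1$, determinant one and distinct eigenvalues, and $\phi$ permutes its eigenlines cyclically.

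A subgroup of $H$ of index $\le J$ defines an extension unramified outside $T$, since $p_1,p_2>J$. By (c), it contains $\langle s,\phi\rangle$. In particular $H$ is not monomial. As $N$ is prime, its abelian normal subgroups are scalar.

By [LP], some normal subgroup of index $\le J$ is, modulo scalars, a product of simple groups of Lie type in characteristic $\ell$. It is irreducible of prime dimension, so there is a single factor. Its derived group $H_0$ has order at least $p_1$. By Steinberg's theorems, the representation of $H_0$ extends to the corresponding simply connected algebraic group, with image $\mathbf H\subset SL(N)$ say.

The connected centralizer of $s$ in $\mathbf H$ is a diagonal maximal torus normalized by $\phi$. An $N$-cycle acts irreducibly on the sum-zero hyperplane of $\mathbb Q^N$. So this torus has rank $N-1$, and $\mathbf H=SL(N)$. Thus $H_0$ is $SL_N$ or $SU_N$ over a large finite field. Its index in $H$ is prime to $\ell$, and being perfect it lies in the image of $G_{L'(\zeta_\ell)}$.

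The conjugates of the powers of $s$ span a submodule of $\mathfrak{gl}_N$ containing the diagonal matrices, hence span everything. The groups $H^1$ and $H^2$ of $H_0$ with coefficients in $\overline{\mathbb F}_\ell$ vanish. Finally, $H^1(H_0,\mathfrak{gl}_N)=0$ by generic cohomology [CPSK, Av], since simple modules of the algebraic group have no self-extensions. ∎

**Lemma 2.4.** *Suppose $\tau_1,\tau_2\in\mathcal G$ have $\bar r_\iota(\tau_1)\cong\bar r_\iota(\tau_2)$ for some $\ell$ and $\iota$. If $\tau_1$ is good, so is $\tau_2$.*

*Proof.* If $\ell\in T$, Steinberg representations of weight $0$ are ordinary [Ge, §5]. Apply Lemma 2.3 and (C3) over $L'$.

Let $\ell\notin T$. One of the two types makes the reduction irreducible over $L'$. If it were reducible over $L'(\zeta_\ell)$, it would be invariant under twisting by $\bar\eps{}^{(\ell-1)/N}$, where $\bar\epsilon$ is the mod $\ell$ cyclotomic character. At some place above $\ell$ it is Fontaine–Laffaille, so its inertial characters have digits in $[0,N-1]$. The twist adds $(\ell-1)/N$ to each digit. This is impossible, since $\ell>N^2$. For $\ell\ne\ell_1,\ell_2$ we conclude by (C1).

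Let $\ell=\ell_i$. At $a_i$, choose local $\overline{\mathbb Z}_\ell$-lattices with the same semisimple reduction. By (E), the absolute Galois group of $W(k)[1/\ell]$ permutes transitively the geometric components of the lifting ring. Take $k$ large. Replacing $\tau_1$ by a conjugate under this group changes neither its reduction, nor its types, nor its goodness. So we may assume that the two lattices connect.

Different lattices in one representation connect over a finite extension [BLGGT, proof of Lemma 1.4.1]. At the other places above $\ell$, apart from $\bar a_i$, the Fontaine–Laffaille rings are smooth. Away from $\ell$, the two representations are both Steinberg or both potentially unramified, so they connect over a finite extension. Now (C2) applies. ∎

*Proof of Theorem 2.1.* By Lemma 2.2, it suffices to show that either all members of $\mathcal G$ are good or none is.

Let $G'$ be a definite unitary group over $E'^+$, attached to a division algebra of degree $N$ over $E'$ ramified exactly above $T$, and unramified at the other finite places. It exists because $N$ is odd. Let $K$ be a maximal compact subgroup of $G'(\mathbb A^\infty)$, hyperspecial outside $T$. Let $\Xi$ be the representation of $K$ inflated from the two finite cuspidal representations given by the types at the $a_i$.

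Let $\mathcal A$ be the space of functions $\varphi:G'(E'^+)\backslash G'(\mathbb A^\infty)\to\Xi$ with $\varphi(gk)=k^{-1}\varphi(g)$. The Hecke operators at the unramified split places are commuting normal operators on $\mathcal A$, and their eigensystems are those of $\mathcal G$ ([Lab, §5]; compare [CHT, §3.3] and [T2, §4]).

Let $\mathbf e$ be the orthogonal projector onto the good eigenspaces. By Lemma 2.4, no good eigensystem is congruent to a bad one at any prime. Hence $\mathbf e$ belongs to the Hecke algebra over the ring of algebraic integers.

We record a consequence of (b). A non-central element of $G'(E'^+)$ generates a subfield of the division algebra, in which no place above $T$ splits. Its eigenvalues are therefore not small. So the stabilizers of the double cosets $x\in G'(E'^+)\backslash G'(\mathbb A^\infty)/K$ are central, and since $\mathcal A\neq0$ we have $\mathcal A=\bigoplus_x\Xi$. Moreover, for $v\in\mathcal V$ write $T_v\varphi(g)=\sum\varphi(gx_i)$ for the first Hecke operator. Then the $gx_i$ lie in distinct double cosets.

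Each diagonal block $\mathbf e_{xx}$ preserves a lattice, so its eigenvalues are algebraic integers. Every Galois conjugate of $\mathbf e$ is again an orthogonal projector, for the conjugate types. Hence all conjugates of these eigenvalues lie in $[0,1]$, and the eigenvalues are $0$ or $1$. Since $\mathbf e_{xx}=\sum_y\mathbf e_{xy}\mathbf e_{xy}^*$, the off-diagonal blocks vanish.

Thus $\mathbf e\varphi(g)=e(g)\varphi(g)$ for projectors $e(g)\in\mathrm{End}\,\Xi$. Commutation with $T_v$ gives $e(gx_i)=e(g)$. So $e$ is right invariant under $G'_v$ for $v\in\mathcal V$. By strong approximation, it is invariant under the finite adelic points of the derived group.

The restriction of $\Xi$ to the product of the two special linear groups is irreducible, because characters of order $p_i\ne N$ admit no self-twist of order $N$. So $e(g)$ is scalar, and $e$ factors through the class group in (b). That group is generated by $\mathcal V$, so $\mathbf e$ is $0$ or $1$. ∎

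## 3. Automorphic induction and tensor products

Let $E$ be admissible. For isobaric $\Sigma,\Sigma'$, we say that **$\Sigma\boxtimes\Sigma'$ exists** if some isobaric representation has component $\Sigma_v\otimes\Sigma'_v$ at every finite $v$ such that $\Sigma$ and $\Sigma'$ are unramified at $v$ and $\bar v$.

**Lemma 3.1.** *Suppose that an isobaric $\Omega$ agrees with $\Sigma\otimes\Sigma'$ at almost all places. Then*
$$\gamma(s,\Omega_v\otimes\chi)=\gamma(s,\Sigma_v\otimes\Sigma'_v\otimes\chi)$$
*for every place $v$ and every character $\chi$. Moreover:*

*(a) At infinite $v$, the two parameters, written as $\bigoplus z^{a_i}\bar z^{b_i}$, have the same multisets $\{a_i\}$ and $\{b_i\}$.*

*(b) At finite $v$, their semisimplifications have the same conductor and the same unramified constituents.*

*Proof.* This is the usual comparison of functional equations. Let $R_v(s,\chi_v)$ be the quotient of the two $\gamma$-factors. Then $\prod_vR_v=1$ for every Hecke character $\chi$. The determinants agree, so $R_v=1$ when $v$ is finite and $\chi_v$ is highly ramified [De, Lemme 4.16].

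We can prescribe $\chi$ on the units at the bad places and take $\chi_v=(z/|z|)^{k_v}$ at infinity, with arbitrary $k_v$. So each archimedean $R_v$ is independent of $k_v$. Its zeros and poles move to infinity with $k_v$, to the left for the $a_i$ and to the right for the $b_i$. Hence it has none. This gives (a), and $R_v=1$.

Each finite place can now be isolated. The divisor of a $\gamma$-factor determines the unramified constituents, and the remaining monomial determines the conductor. ∎

Fix a split place $b$ of $E^+$ and a prime $N\ge5$. Choose a prime modulo which $q_b$ has order $N$; one exists by Zsigmondy's theorem. Let $\rho$ be a depth zero supercuspidal representation whose inertial characters have that prime order. A cohomological $\tau$ is **of type $(N,b)$** if $\tau_b$ is an unramified twist of $\rho$.

**Proposition 3.2.** *Let $\Pi$ be either*

*(i) $\mathrm{Ind}_{M/E}\Sigma$, with $M/E$ a CM extension and $\Sigma$ isobaric over $M$; or*

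*(ii) $\Sigma\otimes\Sigma'$, with $\Sigma$ and $\Sigma'$ isobaric over $E$.*

*Let $N>2\dim\Pi$. Suppose that there are weights arbitrarily far from the walls such that, for every $\tau$ of type $(N,b)$ and of one of these weights, $\tau_M$ exists in case (i), and $\Sigma'\boxtimes\tau$ exists in case (ii).*

*Then some isobaric representation agrees with $\Pi$ above every finite place of $E^+$, other than $b$, above which the data are unramified.*

*Proof.* Let $S$ consist of the infinite places, the ramified places, $b$, two further split places $a$ and $w$, and the places where $\psi_F$ ramifies. We can keep any given unramified place other than $b$ outside $S$.

Write $N=2m+1$. Add to $\Pi$ enough copies of $|\cdot|^C$ to reach dimension $m$, where $C$ exceeds all the exponents of $\Pi$ by more than $1$. Twist the sum by $\eta=\eta_0\circ N_{E/E^+}$, where $\eta_0$ is unitary, unramified outside $S$, and highly ramified at the finite places of $S$. Call the result $\Pi'$. We check the hypotheses of Theorem 1.1.

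For $\tau\in\mathcal F_j(\mu)$, the function $L^S(s,\Pi'\times\tau)$ is a product of partial Rankin–Selberg $L$-functions. At a finite $v\in S\setminus\{w\}$, the depths of $\tau_M$ and $\Sigma'\boxtimes\tau$ are bounded independently of $j$ and $\mu$, by Lemma 3.1(b) in the second case. The ramification of $\eta$ at $a$ therefore excludes poles. Polynomial growth follows from [GS] and the Phragmén–Lindelöf principle. It remains to examine the $\gamma$-factors at $S$.

At infinity and at $w$, Lemma 3.1 shows that they are those of $\Pi'_v\otimes\tau_v$, up to constants independent of $\tau$. At infinity they depend only on $\mu$, and they have no poles in a fixed left half-plane because $\tau_\infty$ is tempered.

At the two places above $w$, the $L$-factors are trivial for large $j$, and the total conductor is a constant multiple of $Q_j$. The components of $\tau$ at these two places are dual to each other. Their unramified twisting parameters therefore cancel in the product of the two $\epsilon$-factors.

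At the other finite places of $S$, [De, Lemme 4.16] shows that the factor is a monomial that depends on $\tau$ only through $\det\tau_v(y_v)$. Here $y_v$ is determined by $\eta_v$ and $\psi_v$. For a pair of split places these values cancel. At an inert place $\det\tau_v$ is trivial, since it is unramified and $\det\tau$ is trivial on the ideles of $E^+$ for odd $N$.

Theorem 1.1 now applies. The exponents of a cuspidal constituent lie in an open interval of length one that does not depend on the place. So the constituents accounting for the copies of $|\cdot|^C\eta$ separate from the others. Remove them and untwist. By [JS], the result does not depend on $S$. ∎

**Corollary 3.3.** *Let $M/E$ be an extension of admissible fields and $\Sigma$ an isobaric representation over $M$. Then some isobaric representation over $E$ agrees with $\mathrm{Ind}_{M/E}\Sigma$ at almost all places.*

*Proof.* Choose $b$ split completely in $M$. Then Theorem 2.1 applies to every $\tau$ of type $(N,b)$, and Proposition 3.2(i) gives the result. ∎

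**Lemma 3.4.** *Let $\tau,\tau'$ have types $(N,b),(N',b)$ with $N\ne N'$. Suppose that $r=r_\iota(\tau)\otimes r_\iota(\tau')$ has distinct Hodge–Tate weights. Then $\tau\boxtimes\tau'$ exists.*

*Proof.* The representation $r$ is already irreducible at $b$, where Frobenius permutes transitively $NN'$ distinct characters of inertia. It belongs to a regular, odd, polarized compatible system. Hence it is automorphic over a Galois CM extension $L/E$ in which any given finite set of places splits completely ([BLGGT, Theorem 5.4.1], in the form [CEG, Theorem 2.1.16]). Choose the set to contain $b$, together with places whose completions have no common non-trivial root of unity of odd order. Then $L$ is admissible and $r|_{G_L}$ is irreducible.

By Brauer's theorem, write $1=\sum n_i\,\mathrm{Ind}_{M_i/E}\chi_i$ with $L/M_i$ solvable. By (A), $r|_{G_{M_i}}$ corresponds to a unitary cuspidal $\Sigma_i$. Corollary 3.3, applied to the $\Sigma_i\chi_i$, expresses $\tau\otimes\tau'$ at almost all places as $\sum m_k\sigma_k$. Here the $m_k$ are integers and the $\sigma_k$ are distinct cuspidal representations. They are unitary, because their Satake parameters are.

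Comparing orders of poles at $s=1$ gives
$$\sum m_k^2=-\sum_in_i\operatorname*{ord}_{s=1}L^S(s,\Sigma_i\times\check\Sigma_i\chi_i)=\sum_{\chi_i=1}n_i=1 .$$
So $\tau\otimes\tau'$ agrees almost everywhere with a single cuspidal representation. At a place where $\tau$ and $\tau'$ are unramified, Lemma 3.1(b) identifies the semisimplifications. They are tempered, so there is no room for monodromy. ∎

**Theorem 3.5.** *Over an admissible field, $\Sigma\boxtimes\Sigma'$ exists for all isobaric $\Sigma$ and $\Sigma'$.*

*Proof.* Let $\tau$ be of type $(N,b)$. Choose a large prime $N'$. For $\tau'$ of type $(N',b)$ and of weight far enough from the walls, Lemma 3.4 applies. By Proposition 3.2(ii), $\Sigma'\boxtimes\tau$ exists.

This holds for every $\tau$ of type $(N,b)$. Apply Proposition 3.2(ii) again, to $\Sigma\otimes\Sigma'$, with $N$ large and with two different choices of $b$. ∎

## 4. Comparison of exponents at different places

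Let $E$ be admissible. For an isobaric $\Sigma$, write $\Sigma^k$ for its $k$-fold $\boxtimes$-power. We write cuspidal constituents as $\sigma|\cdot|^t$, with $\sigma$ unitary and $t$ real. Call a finite place $v$ *regular* for $\Sigma$ if $\Sigma$ is unramified at $v$ and $\bar v$.

**Proposition 4.1.** *(a) The multiset of exponents of an isobaric $\Sigma$ is the same at all regular places. Let $\theta(\Sigma)$ be its largest element.*

*(b) Let $\sigma,\sigma'$ be unitary cuspidal. Every constituent $\sigma''|\cdot|^t$ of $\sigma\boxtimes\sigma'$ has $t\le\theta(\sigma)$.*

*Proof.* (a) For $z>1$, let $D_v(\Sigma)=\sum z^{e}$, summed over the exponents at $v$. Let $u$ and $v$ be regular. At both places, the exponents of a constituent $\sigma|\cdot|^t$ of $\Sigma^k$ lie within $\frac12$ of $t$. Summing over the constituents gives
$$D_v(\Sigma)^k=D_v(\Sigma^k)\le z\,D_u(\Sigma^k)=z\,D_u(\Sigma)^k.$$
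Let $k\to\infty$, and then exchange $u$ and $v$. We find that $D_u(\Sigma)=D_v(\Sigma)$ for all $z>1$.

(b) Let $\Omega=\sigma\boxtimes\sigma'$, and take $t$ maximal. Then $L^S(s,\Omega\times\overline\Omega)$ has a pole at $s=1+2t$, since Rankin–Selberg $L$-functions of unitary pairs do not vanish in $\mathrm{Re}\,s\ge1$. Let $A_v,A'_v$ be the Satake matrices of $\sigma,\sigma'$. The logarithm of this $L$-function is
$$\sum_{v,k}\frac{|\mathrm{tr}\,A_v^k|^2\,|\mathrm{tr}\,A_v'^{\,k}|^2}{k\,q_v^{ks}} .$$
It is bounded termwise by a multiple of $\log L^S(s-2\theta(\sigma),\sigma'\times\check\sigma')$, which converges for $s>1+2\theta(\sigma)$. ∎

*Proof of Theorem A.* Fix finitely many finite places of $F$. Choose a solvable totally real $R/F$ that makes the semisimplified parameters of $\pi$ unramified above them. Put $E=R(\sqrt{-t_1},\sqrt{-t_2})$, with distinct large primes $t_i\equiv3\pmod4$. This field is admissible.

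By [AC], the base change $\Sigma=\pi_E$ is an isobaric sum of unitary cuspidal representations, with the same local exponents as $\pi$. Those of our places that were monodromy-free have become regular. Part (i) now follows from Proposition 4.1(a), and it implies the first case of (ii).

Suppose that $\pi$ is induced from unitary characters at a real place. At a place $v$ of $E$ above it, all the numbers $a_i,b_i$ of $\Sigma_v$ are purely imaginary. By Lemma 3.1(a), the same holds for every $\Sigma^k$. Looking at central characters at $v$, we see that every constituent of $\Sigma^k$ has $t=0$. Hence $k\,\theta(\Sigma)<\frac12$ for all $k$, and $\theta(\pi)=0$. The exponents of a unitary representation are symmetric about $0$, so they all vanish. This completes (ii).

For (iii), let $v$ lie above the tempered place, which we include among the fixed places if it is finite. By Lemma 3.1, the exponents of the semisimplification of $(\Sigma^k)_v$ lie in $\frac12\mathbb Z$. Those of a constituent $\sigma|\cdot|^t$ are symmetric about $t$, so $t\in\frac14\mathbb Z$.

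Let $\mathcal C$ be the set of unitary $\sigma$ that occur in this way, for some $k$. For $\sigma,\sigma'\in\mathcal C$, take a constituent $\sigma''|\cdot|^t$ of $\sigma\boxtimes\sigma'$ that carries the largest exponent. Then $\sigma''\in\mathcal C$, and
$$\theta(\sigma'')=\theta(\sigma')+\theta(\sigma)-t,\qquad t\in\tfrac14\mathbb Z,\qquad t\le\theta(\sigma).$$
If $\theta(\sigma)\notin\frac14\mathbb Z$, then $\theta(\sigma'')-\theta(\sigma')$ is bounded below by a positive number that depends only on $\sigma$. Iterating contradicts the bound $\theta<\frac12$ on $\mathcal C$. So $\theta(\sigma)\in\{0,\frac14\}$ for all $\sigma\in\mathcal C$, and in particular for the constituents of $\Sigma$. ∎

The next statement was conjectured by Ramakrishnan for all cuspidal representations, and proved by him for $n=2$ [Ra].

**Corollary 4.2.** *Let $\pi$ be as in Theorem A(ii), and let $\pi'$ be any unitary cuspidal representation of $GL(n,\mathbb A_F)$. If $\pi_v\cong\pi'_v$ outside a set of upper Dirichlet density less than $1/2n^2$, then $\pi\cong\pi'$.*

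*Proof.* The representation $\pi'$ is tempered at one unramified place, so Theorem A applies to it as well. Suppose $\pi\not\cong\pi'$. Rankin–Selberg theory gives
$$\sum_v|\mathrm{tr}\,A_v-\mathrm{tr}\,A'_v|^2q_v^{-s}\sim2\log\frac1{s-1}\qquad(s\to1^+).$$
Each coefficient is at most $4n^2$, so the exceptional set has upper density at least $1/2n^2$. ∎

**Corollary 4.3.** *Let $\pi$ be cuspidal on $GL(4)$ over an admissible field. Then $L^S(s,\pi,r)$ is meromorphic on $\mathbb C$ for every algebraic representation $r$ of $GL(4,\mathbb C)$.*

*Proof.* The representation ring is generated by the standard representation, its dual, its exterior square and $\det^{\pm1}$. The exterior square of $\pi$ is automorphic [Ki]. By Theorem 3.5, $L^S(s,\pi,r)$ is a quotient of products of standard $L$-functions. ∎
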